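\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathfrak F}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Stationary viscous flows past a rotating cylinder with nonzero velocity at infinity: existence at every Reynolds number, inviscid limit and leading term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary Navier--Stokes system in the plane, outside a circular cylinder which translates and rotates, under the no-slip condition. For every Reynolds number and every sufficiently fast rotation we construct a solution that attains the prescribed velocity at infinity. At all large Reynolds numbers it suffices that the surface speed is at least ten times the speed of translation. Thus Leray's plane exterior problem is solvable for such a body. As the viscosity tends to zero, the solutions approach potential flows with circulation, and their boundary layers obey Prandtl's equations. The force on the body, which is the coefficient of the leading term at infinity, equals the Kutta--Joukowski lift up to an exponentially small error. In particular, the drag is exponentially small.
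\end{abstract}

\section{Introduction}

This paper is concerned with the existence and the asymptotic structure of solutions to the problem
\begin{equation}\label{ns}
-\nu\Delta u+(u\cdot\nabla)u+\nabla p=0,\quad \Div u=0
\qquad\text{in }\Omega:=\{x\in\mathbb R^2:|x|>1\},
\end{equation}
\begin{equation}\label{bc}
u(x)=(-x_2,x_1)\ \text{ for }|x|=1,\qquad
u(x)\to\delta e_1\ \text{ for }|x|\to\infty .
\end{equation}
Here $u$ and $p$ are the velocity and the pressure of a viscous incompressible fluid around a rigid circular cylinder. The cylinder has radius $a$, moves with constant speed $U>0$ and spins about its axis with constant angular velocity $\varrho>0$. Lengths are measured in units of $a$, and velocities in units of $\varrho a$. If $\nu_*$ is the kinematic viscosity, $\mathrm{Re}=Ua/\nu_*$ the Reynolds number and $\alpha=\varrho a/U$ the spin ratio, then
\[
\delta=1/\alpha,\qquad \nu=1/(\alpha\,\mathrm{Re}).
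\]

In three dimensions, the flow past a translating and rotating body is well understood when the translation is not orthogonal to the axis of rotation. Solutions exist for rigid motions of any size, and they decay like the Oseen fundamental solution \cite{Ga,GK}. Their leading term was found by Kyed \cite{K} and, with pointwise bounds for the remainder, by Deuring, Kra\v cmar and Ne\v casov\'a \cite{DKN}. Its coefficient is given by the force on the body, which these results leave undetermined.

In the plane, existence itself is the main difficulty. Leray \cite{Le} constructed solutions with finite Dirichlet integral in 1933, but could not show that they take the prescribed value at infinity. Much is now known about these solutions \cite{GW,Am,KPR}, and the problem is solved for small data by the work of Finn and Smith \cite{FS} and of Korobkov and Ren \cite{KR}. Flows in the whole plane driven by a given force are treated in \cite{GKR}. To our knowledge, no solution with a prescribed nonzero velocity at infinity has been constructed at large Reynolds number for any rigid body with the no-slip condition.

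For a rapidly spinning cylinder there is a classical formal theory, due to Glauert \cite{Gl}, Moore \cite{Mo} and Wood \cite{Wo}. It predicts that closed streamlines surround the body, that the vorticity stays in a thin periodic boundary layer, and that the force is a pure lift. The rigorous results in this direction that we know of concern a fluid at rest at infinity \cite{HW,GHM,HK,PZ}, bounded domains with nearly constant wall speed \cite{FGLT}, or the boundary layer equations alone \cite{DIN}.

Our main result, Theorem \ref{main} below, gives a solution of (\ref{ns}), (\ref{bc}) whenever
\begin{equation}\label{range}
\alpha\ge\max\{10,\ C_0/\mathrm{Re},\ 1/\mathrm{Re}^2\},
\end{equation}
where $C_0$ is an absolute constant. So every Reynolds number is admitted, and for large $\mathrm{Re}$ the only condition is $\alpha\ge10$. Outside a thin layer the solution is close to the potential flow with circulation $2\pi\kappa$, for a number $\kappa$ with $|\kappa-1|\le2\delta+o(1)$ as $\nu\to0$. The force on the cylinder is
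\begin{equation}\label{kj}
\FF=-2\pi\kappa\delta\,e_2+O(e^{-c/\sqrt\nu}).
\end{equation}
This establishes the Magnus effect for the full Navier--Stokes system. It also evaluates the coefficient in the plane counterpart of the expansions in \cite{K,DKN} (Corollary \ref{lead}). The boundary layer is described in Corollary \ref{prandtl}. We do not prove uniqueness, and Leray's problem for a body that does not rotate is not addressed by our method.

The difficulty is that, for fixed $\alpha$, the velocity changes by an amount of order one across a layer of thickness $\sqrt\nu$. We do not expand the solution in $\nu$, and we do not linearize around the layer. Instead we prove a priori estimates for all solutions in a certain open set and use the Leray--Schauder degree. The estimates have three sources. Closed streamlines confine the vorticity, which is a quantitative form of the Prandtl--Batchelor principle \cite{Ba}. The direction of the velocity satisfies an elliptic equation, which keeps the pressure almost constant across the layer. Finally, the total head satisfies an approximate two-sided maximum principle, which excludes reversed flow. The equation for the direction was used for ideal fluids by Hamel and Nadirashvili \cite{HN}, and our way of testing it is related to the positivity estimate of Guo and Nguyen \cite{GN}. The one-sided maximum principle for the head is classical \cite{GW}.

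Section 2 collects auxiliary results and introduces an approximate problem. Section 3 contains the main theorem, its proof and the two corollaries.

\section{Notation and preliminaries}

We use polar coordinates $(r,\theta)$, with unit vectors $e_r,e_\theta$, and write $u_\theta=u\cdot e_\theta$. Put
\[
y:=r-1,\qquad d:=\min\{y,1\},\qquad S_t:=\{0<y<t\},\qquad A:=S_1 .
\]
For $b\in\mathbb R^2$ let $b^\perp:=(-b_2,b_1)$, and let $\nabla^\perp:=(-\partial_2,\partial_1)$. The letters $C,c$ denote positive absolute constants, unless a dependence is indicated. We always assume $0<\nu\le1/8$. A quantity is called \emph{negligible} if it is bounded by $Ce^{-c/\sqrt\nu}$. This property is preserved under multiplication by a fixed power of $\nu$. The symbol $O(\nu^\infty)$ stands for a quantity bounded by $C(n)\nu^n$ for every $n$.

The potential flow with circulation $2\pi\kappa$, and its slip velocity on $\partial\Omega$, are
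\[
u^\kappa:=\nabla^\perp\psi^\kappa,\qquad
\psi^\kappa:=\kappa\log r-\delta(r-r^{-1})\sin\theta,\qquad
q(\theta):=\kappa-2\delta\sin\theta .
\]
The force on the cylinder is
\[
\FF:=\int_{r=1}\bigl(-p\,e_r+\nu(\nabla u+\nabla u^T)e_r\bigr)\,ds .
\]
For functions on $\Omega$ we set $\|f\|_*:=\|f\|_{24/13}+\|f\|_\infty$. What matters about the exponent $24/13$ is that it lies between $3/2$ and $2$.

\begin{lem}\label{green}
For $\|f\|_*<\infty$ define
\[
Gf(x):=\frac1{2\pi}\int_\Omega\log\frac{|x|\,|x-z|}{|z|\,|x-z^*|}\,f(z)\,dz,
\qquad z^*:=z/|z|^2 .
\]
Then $\Delta Gf=f$ in $\Omega$, $Gf=0$ on $\partial\Omega$, and $\partial_rGf$ has mean zero on $\partial\Omega$. Moreover $\|\nabla Gf\|_\infty\le C\|f\|_*$, $\nabla Gf(x)\to0$ as $|x|\to\infty$, and $\nabla^2Gf\in L^2(\{r>2\})$.
\end{lem}

\noindent{\bf Proof:} The first three properties are read off from the kernel. Its gradient is $(x-z)/|x-z|^2$ plus a term of modulus $(|x||z||x-z^*|)^{-1}\le(|x||x-z|)^{-1}$. Since $|x|^{-1}\in L^{3/2}+L^{24/11}$ and $f\in L^3\cap L^{24/13}$, the bound and the decay of $\nabla Gf$ follow. The first term contributes a function with gradient in $L^2$, because $f\in L^2$. The second contributes a harmonic function of order $|x|^{-2}$. \hfill$\Box$

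\begin{lem}\label{ident}
Let $(u,p)$ be a smooth solution of the equations (\ref{ns}) in an open set, with $u=\nabla^\perp\psi$. Put $\omega:=\curl u=\Delta\psi$, $\Phi:=p+|u|^2/2$ and $\LL:=u\cdot\nabla-\nu\Delta$. Then
\begin{equation}\label{head}
\nabla\Phi=\omega\nabla\psi+\nu\nabla^\perp\omega,\qquad
\LL\omega=0,\qquad \LL\Phi=-\nu\omega^2 .
\end{equation}
Where $u\ne0$, write locally $u=e^\tau(\cos\varphi,\sin\varphi)$. Then
\begin{equation}\label{angle}
|u|^2\nabla\varphi=-\bigl((u\cdot\nabla)u\bigr)^\perp,\qquad
\Div(|u|^2\nabla\varphi)=\nu\Delta\omega,\qquad
\nabla\varphi+\nabla^\perp\tau=\frac{\omega u}{|u|^2}.
\end{equation}
\end{lem}

\noindent{\bf Proof:} We have $(u\cdot\nabla)u=\nabla|u|^2/2-\omega\nabla\psi$ and $\Delta u=\nabla^\perp\omega$. This gives the first identity in (\ref{head}). Its curl is the second. Its divergence, together with $u\cdot\nabla\Phi=\nu\nabla\psi\cdot\nabla\omega$, gives the third. The first identity in (\ref{angle}) follows from $|u|^2\nabla\varphi=u_1\nabla u_2-u_2\nabla u_1$ and $\Div u=0$. Its divergence is $u\cdot\nabla\omega=\nu\Delta\omega$. The last identity is immediate at a point where $u$ is a positive multiple of $e_1$, and it is invariant under rotations. \hfill$\Box$

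\begin{lem}\label{local}
Let $u=\nabla^\perp\psi$ be smooth for $1\le r<2$ and solve (\ref{ns}) there, with $u=e_\theta$ on $\partial\Omega$ and $|u|\le2$. Then
\begin{equation}\label{crude}
|\nabla u|+\nu|\nabla^2u|+|\nabla p|\le C/\nu\quad\text{in }S_{3/4}.
\end{equation}
With $v:=u-e_\theta/r$, we have for $0<h\le1/4$
\begin{equation}\label{stokes}
\nu\|\nabla\omega\|_{L^2(S_h)}\le C\|(u\cdot\nabla)u\|_{L^2(S_{2h})}
+C\nu h^{-1}\|\nabla v\|_{L^2(S_{2h})}.
\end{equation}
\end{lem}

\noindent{\bf Proof:} Normalize $\psi=0$ on $\partial\Omega$. The function $\phi=\psi-\log r$ vanishes there together with its gradient, and $\nu\Delta^2\phi=\curl\Div(u\otimes u)$. We use the local $L^s$ estimates for the biharmonic Dirichlet problem \cite{ADN}. The rescaled function $\nu^{-1}\phi(x_0+\nu x)$ has bounded gradient and solves the same equation with viscosity one. Up to an additive constant, it is therefore bounded successively in $W^{2,s}$, $W^{3,s}$ and $W^{4,s}$ near the origin, for each $s<\infty$. This proves (\ref{crude}). For (\ref{stokes}), cover $S_h$ by discs of radius $3h/2$ centred on $\partial\Omega$, with bounded overlap, and add the scaled $W^{3,2}$ estimates. \hfill$\Box$

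\begin{lem}\label{morrey}
Let $0<h\le1$. If $\|\nabla Z\|_{L^2(S_h)}\le Mh^{1/2}$ and $\|\nabla Z\|_{L^\infty(S_h)}\le Mh^{-5}$, then $|Z(r,\theta)-Z(1,\theta)|\le CMh^{1/4}$ in $\overline{S_h}$.
\end{lem}

\noindent{\bf Proof:} Interpolation gives $\|\nabla Z\|_{36/17}\le Mh^{7/36}$. Morrey's inequality on a polar box of side $h$ contributes the factor $h^{1/18}$. \hfill$\Box$

\medskip
The next lemma will control the wake. It requires no decay of the drift.

\begin{lem}\label{wake}
There is $\varepsilon_0>0$ with the following property. Let $V$ be a continuous solenoidal field on $\mathbb R^2$ with $|V-e_1|\le\varepsilon_0$. Let $\mu>0$ and $F,g\in L^2\cap L^{8/7}$. If $z\in H^1(\mathbb R^2)$ solves
\[
-\Delta z+V\cdot\nabla z+\mu z=\Div F+\mu g,
\]
then $\|z\|_{24/13}\le C(\|F\|_{8/7}+\mu^{1/2}\|g\|_{8/7})$.
\end{lem}

\noindent{\bf Proof:} Write $V=\nabla^\perp\psi_V$ and use $(x_1,-\psi_V)$ as coordinates. This is a $C^1$ diffeomorphism of $\mathbb R^2$ with Jacobian $V_1$. The equation becomes
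\[
-\Div(B\nabla z)+\partial_1z+\mu bz=\Div\tilde F+\mu\tilde g,
\qquad |B-I|+|b-1|\le C\varepsilon_0,
\]
and the norms of $\tilde F,\tilde g$ are comparable to those of $F,g$. Thus
\[
z=(-\Delta+\partial_1+\mu)^{-1}(\Div H+\mu^{1/2}k),
\]
\[
H:=(B-I)\nabla z+\tilde F,\qquad k:=\mu^{1/2}\bigl((1-b)z+\tilde g\bigr).
\]
The quotients of $\xi_i\xi_j$, $\mu^{1/2}\xi_j$ and $\mu$ by $|\xi|^2+i\xi_1+\mu$ are $L^s$ multipliers for $1<s<\infty$, uniformly in $\mu$, by the Marcinkiewicz theorem. For small $\varepsilon_0$ the right-hand side is therefore a contraction in the norm $\|\nabla z\|_s+\mu^{1/2}\|z\|_s$, both for $s=2$ and for $s=8/7$. The iteration starting from zero converges in both norms, and its limit is $z$. Hence
\[
\|H\|_{8/7}+\|k\|_{8/7}\le C(\|F\|_{8/7}+\mu^{1/2}\|g\|_{8/7}).
\]
The kernel of $(-\Delta+\partial_1+\mu)^{-1}$ is $\Gamma=\int_0^\infty(4\pi t)^{-1}e^{-\mu t-|x-te_1|^2/(4t)}dt$, so
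\[
|\nabla\Gamma|+\mu^{1/2}\Gamma\le C\int_0^\infty t^{-3/2}e^{-|x-te_1|^2/(8t)}dt
\le C|x|^{-1}e^{-(|x|-x_1)/4}.
\]
The last function is in weak $L^{3/2}$. Young's inequality completes the proof. \hfill$\Box$

\medskip
We will quote two known results. For the first, see \cite{Ra,IV}. The second is due to Smith \cite{Sm} and Sazonov \cite{Sa}; see also \cite[Chapter XII]{Ga}. It is needed only for Corollary \ref{lead}.

\begin{theo}\label{circle}
Let the circle group act continuously by linear isometries on a Banach space $X$, and let $X_0$ be the subspace of fixed vectors. Let $\mathcal O\subset X$ be open, bounded and invariant. Let $T:\overline{\mathcal O}\to X$ be compact and equivariant, without fixed points on $\partial\mathcal O$. Then the Leray--Schauder degrees satisfy
\[
\deg(I-T,\mathcal O,0)=\deg\bigl((I-T)|_{X_0},\mathcal O\cap X_0,0\bigr).
\]
\end{theo}

\begin{theo}\label{smith}
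Let $\delta>0$, and let $(u,p)$ be a smooth solution of (\ref{ns}), (\ref{bc}) with $\nabla u\in L^2(\Omega)$, the limit in (\ref{bc}) being uniform. Let $E$ be the velocity part of the fundamental solution of the Oseen system $-\nu\Delta w+\delta\partial_1w+\nabla p=f$, $\Div w=0$. Then $u(x)=\delta e_1-E(x)\FF+O(|x|^{-1+\eta})$ as $|x|\to\infty$, for every $\eta>0$.
\end{theo}

We now introduce the approximate problem. Let $R>2$ and $\lambda=(\delta,\sigma,\mu)\in[0,1/10]\times[0,1]\times[1/R,1]$. Let $m=1$ for $r\le2$, $m=\sigma$ for $2<r\le R$, and $m=0$ for $r>R$. For $f\in X:=C(\{1\le r\le R\})$ put
\[
\psi[f]:=\log r-\delta(r-r^{-1})\sin\theta+G(mf),\qquad u[f]:=\nabla^\perp\psi[f].
\]
We look for $\omega\in H^1(\Omega)\cap C(\overline\Omega)$, smooth for $1\le r<2$, such that $\psi=\psi[\omega]$ and $u=u[\omega]$ satisfy
\begin{equation}\label{approx}
\begin{gathered}
u\cdot\nabla\omega-\nu\Delta\omega+\mu\one_{r>2}\,\omega=0\quad\text{in }\Omega,\\
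\partial_r\psi=1\ \text{ on }\partial\Omega,\qquad \int_{\partial\Omega}\partial_r\omega\,ds=0 .
\end{gathered}
\end{equation}
For such a solution, the field $\omega\nabla\psi+\nu\nabla^\perp\omega$ is irrotational in $A$ and has no circulation around the cylinder. Therefore $u$ solves (\ref{ns}) in $A$ with a single-valued pressure, and $u=e_\theta$ on $\partial\Omega$.

\begin{lem}\label{map}
There is a continuous map $(\lambda,f)\mapsto T_\lambda f\in X$, compact on bounded sets, such that every fixed point of $T_\lambda$ is the restriction of a solution of (\ref{approx}). For $\lambda=(0,0,1)$ the map $T_\lambda$ commutes with rotations. In this case $T_\lambda f=f(2)\,\omega_0$ for radial $f$, where $\omega_0$ is radial and $\omega_0(2)<1$.
\end{lem}

\noindent{\bf Proof:} Let $\mathcal W$ consist of all $\phi\in H^2(A)$ which are constant on $r=2$ and satisfy $\phi=\partial_r\phi=0$ on $r=1$. On $\mathcal W$ the norm $\|\Delta\phi\|_2$ is equivalent to that of $H^2$. So, given $f$, there is a unique $\tilde\psi\in H^2(A)$ with $\tilde\psi=0$ and $\partial_r\tilde\psi=1$ on $r=1$, with $\tilde\psi-\psi[f]$ constant on $r=2$, and with
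\begin{equation}\label{weak}
\nu\int_A\Delta\tilde\psi\,\Delta\phi+\int_Af\,u[f]\cdot\nabla\phi
=\nu\int_{r=2}f\,\partial_r\phi\,ds\qquad(\phi\in\mathcal W).
\end{equation}
By local regularity, $z:=\Delta\tilde\psi$ belongs to $W^{1,4}(S_{1/2})$. Let $\omega\in H^1(\Omega)$ solve the differential equation in (\ref{approx}) with drift $u[f]$ and with $\omega=z$ on $\partial\Omega$. It exists and is unique by the Lax--Milgram lemma, since $\mu>0$ and the drift is bounded and solenoidal. We define $T_\lambda f$ as the restriction of $\omega$. It depends continuously on $(\lambda,f)$, and it is bounded in $W^{1,4}(\{1<r<R\})$ when $f$ is bounded. This gives compactness.

Let $f$ be a fixed point. By (\ref{weak}) and the equation for $\omega$, we have $\int_A(z-\omega)\Delta\phi=0$ for $\phi\in\mathcal W\cap H^1_0(A)$. So $z-\omega$ is harmonic. As it vanishes on $r=1$, the identity extends to all $\phi\in H^2\cap H_0^1(A)$, and $z=\omega$ in $A$. Then $\tilde\psi-\psi[f]$ is a multiple of $\log r$. It is zero, because its radial derivative has mean zero on $r=1$. Thus $\partial_r\psi[f]=1$ there, and elliptic regularity gives smoothness for $1\le r<2$. The flux condition in (\ref{approx}) follows from (\ref{weak}) with $\phi=0$ near $r=1$ and $\phi=1$ near $r=2$.

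For $\lambda=(0,0,1)$ the construction commutes with rotations. If $f$ is radial, the drift terms vanish and (\ref{weak}) gives $z\equiv f(2)$. Hence $T_\lambda f=f(2)\omega_0$, where $\omega_0$ is the radial solution with boundary value $1$. The strong maximum principle yields $\omega_0(2)<1$. \hfill$\Box$

\section{Existence, inviscid limit and leading term}

The conditions on $\nu$ and $\delta$ in the following theorem are equivalent to (\ref{range}) with $C_0=1/\nu_0$.

\begin{theo}\label{main}
There are absolute constants $\nu_0,c,C>0$ with the following property. Let
\[
0<\nu\le\nu_0,\qquad \nu^2\le\delta\le1/10 .
\]
Then (\ref{ns}), (\ref{bc}) has a solution $(u,p)$ which is smooth in $\overline\Omega$, satisfies $\nabla u\in L^2(\Omega)$, and tends to $\delta e_1$ uniformly as $|x|\to\infty$. There is a number $\kappa$ such that
\begin{equation}\label{T1}
|\kappa-1|\le2\delta+C\nu^{1/20},
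\end{equation}
\begin{equation}\label{T2}
|u-u^\kappa|\le C\nu^{2/5}/d,\qquad |\curl u|\le C\nu^{-2}e^{-cd/\sqrt\nu}\qquad\text{in }\Omega,
\end{equation}
where $d=\min\{|x|-1,1\}$, and
\begin{equation}\label{T3}
|\FF+2\pi\kappa\delta\,e_2|\le Ce^{-c/\sqrt\nu}.
\end{equation}
\end{theo}

\noindent{\bf Proof of Theorem \ref{main}.} Put $h:=\nu^{1/5}$. Throughout, $\nu$ is assumed to be sufficiently small. We call $\lambda=(\delta,\sigma,\mu)$ \emph{admissible} if $\delta\ge\nu^2$ or $(\sigma,\mu)=(0,1)$. Let $\varepsilon\in(0,1)$ be an absolute constant, to be fixed in Step 4. For $f\in X$ and $u=u[f]$ consider the conditions
\begin{gather}
\|f\|_\infty\le\nu^{-2},\qquad\|\one_{r>2}\,mf\|_*\le\nu^3,\label{O1}\\
u_\theta\ge1/10,\quad |u|\le2\qquad\text{in }\overline A,\label{O2}\\
|u-e_\theta/r|\le\varepsilon\qquad\text{in }\overline{S_{h^3}}.\label{O3}
\end{gather}
In Steps 1--5, $\lambda$ is admissible and $\omega$ is a solution of (\ref{approx}) for which $f=\omega$ satisfies (\ref{O1})--(\ref{O3}). We will show that \emph{all these inequalities are then strict}. No constant depends on $R$ or $\lambda$, and those in Steps 1--4 do not depend on $\varepsilon$. The solution is constructed in Step 6, and the force is computed in Step 7.

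\medskip
{\bf 1. Decay of $\nabla\omega$ across the closed streamlines.}

By (\ref{O2}) we have $y/10\le\psi\le2y$ in $A$. Put $D_t:=\{x\in A:\psi<t\}$ and $D:=D_{1/20}\subset S_{1/2}$. On $D$ the pair $(\theta,\psi)$ is a system of bi-Lipschitz coordinates, with absolute constants. In these coordinates
\begin{equation}\label{mises}
d\theta\,d\psi=(u_\theta/r)\,dx,\qquad u\cdot\nabla=(u_\theta/r)\,\partial_\theta .
\end{equation}
Cut-off functions $\eta(\psi)$ are defined on $D$ and extended by a constant to the rest of $\Omega$. They satisfy $u\cdot\nabla\eta=0$.

If $\eta(\psi)$ has compact support in $D$, then (\ref{head}) gives
\[
\int\omega^2\eta^2=-\int\nabla\Phi\cdot\nabla(\eta^2)=-2\int\eta\eta'\omega|u|^2,
\]
so $\|\omega\eta\|_2\le C\|\eta'\|_2$. Define
\[
\EE(t):=\int_{\Omega\setminus D_t}\Bigl(|\nabla\omega|^2+\frac\mu\nu\one_{r>2}\,\omega^2\Bigr)dx .
\]
Now take $\eta=0$ for $\psi\le t/2$ and $\eta=1$ for $\psi\ge t$. Testing (\ref{approx}) with $\eta^2\omega$ gives $\EE(t)\le C\|\omega\nabla\eta\|_2^2$. Together these estimates yield
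\begin{equation}\label{cacc}
\int_{D_{1/40}\setminus D_t}\omega^2\le Ct^{-1},\qquad\EE(t)\le Ct^{-3}\qquad(0<t\le1/40).
\end{equation}

Next let $l=L\sqrt\nu$ with a constant $L\ge1$, and let $0<t\le1/40$. Denote by $\bar\omega(\psi)$ the mean of $\omega$ with respect to $\theta$ on a streamline. Choose $\zeta(\psi)$ supported in $[t,t+3l]$, equal to $1$ on $[t+l,t+2l]$, with $0\le\zeta\le1$ and $|\zeta'|\le C/l$. We test $\LL\omega=0$ with $\zeta^2\partial_\theta^{-1}(\omega-\bar\omega)$, where $\partial_\theta^{-1}$ is the primitive with mean zero. By (\ref{mises}) and Poincar\'e's inequality in $\theta$, the number $J:=\|\zeta(\omega-\bar\omega)\|_2$ satisfies
\[
J^2\le C\nu\,\EE(t)^{1/2}\bigl(\EE(t)^{1/2}+J/l\bigr),
\qquad\text{hence}\qquad J\le C\sqrt\nu\,\EE(t)^{1/2}.
\]
The flux of $\nabla\omega$ through each streamline in $D$ equals its flux through $\partial\Omega$, which is zero. Let $\eta(\psi)$ increase linearly from $0$ to $1$ on $[t+l,t+2l]$. Testing (\ref{approx}) with $\eta\omega$, we obtain
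\[
\EE(t+2l)\le-\int\omega\,\eta'\,\nabla\psi\cdot\nabla\omega
=-\int(\omega-\bar\omega)\,\eta'\,\nabla\psi\cdot\nabla\omega\le\frac CL\,\EE(t).
\]
Fix $L$ so that $C/L\le1/2$, and iterate from $t=\sqrt\nu$. By (\ref{cacc}),
\begin{equation}\label{expE}
\EE(t)\le C\nu^{-3/2}e^{-ct/\sqrt\nu}\qquad(\sqrt\nu\le t\le1/40).
\end{equation}

\medskip
{\bf 2. Smallness of $\omega$ outside the boundary layer.}

The maximum principle and (\ref{crude}) give $|\omega|\le C/\nu$ in $\Omega$. By (\ref{expE}), $\nabla\omega$ is negligible in $L^2(\{r>9/8\})$. We claim that $\omega$ is negligible in $L^2(\{9/8<r<3\})$. If $\mu=1$, this follows from the second term in $\EE$ and Poincar\'e's inequality.

Otherwise $\delta\ge\nu^2$. By (\ref{O1}) and Lemma \ref{green}, the part $\nabla^\perp G(\one_{r>2}m\omega)$ of $u$ is bounded by $C\nu^3$. The remaining part is harmonic for $r>2$, is bounded by $3$ on $r=2$, and tends to $\delta e_1$. It therefore differs from $\delta e_1$ by at most $C/r$. With $\rho:=\nu^{-3}$ we get
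\begin{equation}\label{far}
|u|\le C\ \text{ in }\Omega,\qquad|u-\delta e_1|\le C\nu^3\le C\nu\delta\ \text{ for }r\ge\rho .
\end{equation}
Consequently $C\nu^{-1}\exp(\delta(x_1+\rho)/(2\nu))$ is a supersolution in the half-plane $x_1<-\rho$, and it dominates $|\omega|$ there. So $\omega$ is negligible for $x_1\le-2\rho$. Poincar\'e's inequality on $\{9/8<r<3\rho\}$, whose constant is bounded by a power of $\rho$, proves the claim.

We now combine the claim with (\ref{expE}), Poincar\'e's inequality, and interior estimates for $\LL\omega=0$ on discs of radius $\nu$. Within distance $C\sqrt\nu$ of the cylinder we use (\ref{crude}) instead, and for $r\ge5/4$ we use the maximum principle. The result is
\begin{equation}\label{point}
|\omega|\le C\nu^{-2}e^{-cd/\sqrt\nu}\ \text{ in }\Omega,\qquad
|\nabla\omega|\le C\nu^{-3}e^{-cy/\sqrt\nu}\ \text{ in }S_{3/4}.
\end{equation}

We also need the following fact:
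\begin{equation}\label{outer}
\|\one_{r>5/4}\,m\omega\|_*\ \text{ is negligible.}
\end{equation}
For $\sigma=0$ it is contained in (\ref{point}). Let $\delta\ge\nu^2$. Subtract a constant from $\psi+\delta x_2$ and cut it off in $\rho<r<2\rho$. By (\ref{far}), this produces a solenoidal field $V$ on $\mathbb R^2$ with $|V-\delta e_1|\le C\nu\delta$ and $V=u$ for $r\ge2\rho$. Let $\chi$ be a cut-off function with $\chi=0$ for $r\le2\rho$ and $\chi=1$ for $r\ge3\rho$. Then
\[
(-\nu\Delta+V\cdot\nabla+\mu)(\chi\omega)=g_0:=\omega\,u\cdot\nabla\chi-2\nu\nabla\chi\cdot\nabla\omega-\nu\omega\Delta\chi .
\]
Put $g:=-(1-\chi)\one_{r>2}\,\omega$. Both $g_0$ and $g$ are supported in $r\le3\rho$ and are negligible in $L^2$. The flux condition in (\ref{approx}) gives
\[
\int g_0=\int(\omega u-\nu\nabla\omega)\cdot\nabla\chi=\mu\int g .
\]
Hence $g_0=\Div F+\mu g$, with $F$ supported in $r\le3\rho$ and negligible in $L^2$. We apply Lemma \ref{wake} in the variable $\delta x/\nu$. All scaling factors are bounded by powers of $1/\nu$, so $\|\chi\omega\|_{24/13}$ is negligible. With (\ref{point}) this proves (\ref{outer}). In particular, both inequalities in (\ref{O1}) are strict.

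\medskip
{\bf 3. Comparison with the potential flow.}

Let $2\pi\kappa$ and $2\pi\kappa'$ be the circulations of $u$ along $r=5/4$ and $y=h^2$, respectively. They are bounded by (\ref{O2}). Since $h^2/\sqrt\nu=\nu^{-1/10}$, it follows from (\ref{point}) and (\ref{outer}) that
\[
\kappa-\kappa'=O(\nu^\infty),\qquad\nabla G(\one_{y>h^2}m\omega)=O(\nu^\infty).
\]
The function $\psi-G(\one_{y>h^2}m\omega)-\psi^{\kappa'}$ is bounded and harmonic for $y>h^2$. It is $O(h^2)$ on the circle $y=h^2$, and hence also outside this circle. The interior gradient estimate gives
\begin{equation}\label{pot}
|u-u^\kappa|\le Ch^2/d\qquad\text{in }\Omega;
\end{equation}
for $y\le2h^2$ this is trivial. In particular,
\begin{equation}\label{edge}
u=q(\theta)e_\theta+O(h)\qquad\text{for }h\le y\le3h,
\end{equation}
and so $q>0$ by (\ref{O2}). By (\ref{head}) and (\ref{point}) we may normalize the pressure in such a way that
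\begin{equation}\label{flat}
|\Phi|+|\nabla\Phi|+|\omega|+|\nabla\omega|=O(\nu^\infty)\qquad\text{for }h^2\le y\le1/2 .
\end{equation}

\medskip
{\bf 4. The direction of the velocity and the pressure in the layer.}

In $A$ we use the notation of Lemma \ref{ident} and write $\varphi=\theta+\pi/2+\beta$ with $|\beta|<\pi/2$. The no-slip condition says that $\beta=\tau=0$ on $\partial\Omega$. Let $\chi$ be a radial cut-off function with $\chi=1$ for $y\le2h$, $\chi=0$ for $y\ge3h$ and $|\nabla\chi|\le C/h$. Put $N:=\|\chi\nabla\varphi\|_2$.

We test the second identity in (\ref{angle}) with $\chi^2\beta$. By (\ref{edge}), $\|\beta\nabla\chi\|_2+\|\chi\nabla\theta\|_2\le Ch^{1/2}$. Also $\int\chi^2\nabla\omega\cdot\nabla\theta=0$. Using (\ref{flat}), we get
\[
cN^2\le Ch^{1/2}N+\nu\int\chi^2\nabla\omega\cdot\nabla\varphi+O(\nu^\infty).
\]
Into the integral we insert the third identity in (\ref{angle}). Since $\tau=0$ and $u\cdot e_r=0$ on $\partial\Omega$, integration by parts produces no boundary terms:
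\begin{align*}
\int\chi^2\nabla\omega\cdot\nabla\varphi
&=\int\chi^2\nabla^\perp\omega\cdot\nabla\tau+\frac12\int\chi^2e^{-2\tau}u\cdot\nabla(\omega^2)\\
&=\int\chi^2\omega^2e^{-2\tau}\,u\cdot\nabla\tau+O(\nu^\infty).
\end{align*}
The same identity shows that $u\cdot\nabla\tau=-u^\perp\cdot\nabla\varphi$. Therefore
\begin{equation}\label{N1}
N\le Ch^{1/2}+C\nu\|\omega\|_{L^4(S_{3h})}^2 .
\end{equation}

By (\ref{angle}), $|(u\cdot\nabla)u|\le4|\nabla\varphi|$ and $|\nabla u|\le C(|\nabla\varphi|+|\omega|)$. Using (\ref{crude}) in $S_{h^3}$ and (\ref{cacc}) outside, we find $\|\omega\|_{L^2(S_{2h})}\le C\nu^{-1}h^{3/2}$. So (\ref{stokes}) gives
\begin{equation}\label{N2}
\nu\|\nabla\omega\|_{L^2(S_h)}\le CN+Ch^{1/2}.
\end{equation}

It remains to bound the $L^4$ norm. The field $v=u-e_\theta/r$ vanishes on $\partial\Omega$, and $\curl v=\omega$. For a radial cut-off function $\zeta$ supported in $y\le4h$ we thus have $\int\omega^4\zeta^4=-\int v\cdot\nabla^\perp(\omega^3\zeta^4)$. H\"older's inequality yields
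\[
\|\omega\zeta\|_4^2\le C\sup_{\operatorname{supp}\zeta}|v|\;\|\zeta\nabla\omega\|_2+C\|\nabla\zeta\|_4^2 .
\]
We use this twice. First take $\zeta=1$ for $y\le h^3/2$ and $\zeta=0$ for $y\ge h^3$. Then $|v|\le\varepsilon$ on its support, by (\ref{O3}). Next take $\zeta=1$ for $h^3/2\le y\le3h$ and $\zeta=0$ for $y\le h^3/4$. Then $\|\zeta\nabla\omega\|_2\le Ch^{-9/2}$, by (\ref{cacc}). In both cases we may arrange $\|\nabla\zeta\|_4^2\le Ch^{-9/2}$. Since $\nu h^{-9/2}=h^{1/2}$,
\begin{equation}\label{N3}
\nu\|\omega\|^2_{L^4(S_{3h})}\le C\varepsilon\,\nu\|\nabla\omega\|_{L^2(S_h)}+Ch^{1/2}.
\end{equation}

The estimates (\ref{N1})--(\ref{N3}) give $N\le C\varepsilon N+Ch^{1/2}$. We now fix $\varepsilon$ so that $C\varepsilon\le1/2$. With (\ref{flat}) and the momentum equation, we conclude that
\begin{equation}\label{key}
\|\nabla\beta\|_{L^2(S_h)}+\|\nabla p\|_{L^2(S_h)}+\nu\|\nabla\omega\|_{L^2(D)}\le Ch^{1/2}.
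\end{equation}
By (\ref{crude}), Lemma \ref{morrey} applies to $\beta$ and to $p$. On $y=h$ we have $p=-q^2/2+O(h)$, by (\ref{edge}) and (\ref{flat}). Hence
\begin{equation}\label{bern}
\beta=O(h^{1/4}),\qquad|u|^2=2\Phi+q(\theta)^2+O(h^{1/4})\qquad\text{in }\overline{S_h}.
\end{equation}
In particular $|\Phi|\le C$ in $D$, and
\begin{equation}\label{wall}
\Phi=\Phi_w+O(h^{1/4})\ \text{ on }\partial\Omega,\qquad\Phi_w(\theta):=\bigl(1-q(\theta)^2\bigr)/2 .
\end{equation}

\medskip
{\bf 5. The speed in the layer.}

We first prove an approximate maximum principle. Let $\Psi$ be smooth on $\overline{D_t}$, with $\Psi\le C$, $|\nabla\Psi|\le C/\nu$, and $\Psi\le0$ on $\partial\Omega$. Suppose that
\begin{equation}\label{sub}
\LL\Psi\le K\nu|\nabla\Psi|^2+K\nu^3|\nabla\omega|^2
\end{equation}
for an absolute constant $K$. Suppose also that either $t=2h$ and $\nabla\Psi=O(\nu^\infty)$ on $\psi=t$, or $t\le2h$ and $\Psi\le0$ on $\psi=t$. Test (\ref{sub}) with $e^{2K\Psi_+}-1$. The transport term vanishes, since $D_t$ is bounded by streamlines. So (\ref{key}) gives
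\[
\int_{D_t}|\nabla\Psi_+|^2\le C\nu^2\int_D|\nabla\omega|^2+O(\nu^\infty)\le Ch .
\]
In the first case $S_h\subset D_t$, and in the second we extend $\Psi_+$ by zero. Lemma \ref{morrey} then shows that
\begin{equation}\label{maxp}
\Psi\le Ch^{1/4}\qquad\text{in }\overline{D_t}\cap\overline{S_h}.
\end{equation}

By (\ref{head}) and (\ref{O2}),
\begin{equation}\label{omphi}
\omega^2\le C|\nabla\Phi|^2+C\nu^2|\nabla\omega|^2 .
\end{equation}
Thus the principle applies to $\Psi=\pm\Phi-\max_{\partial\Omega}(\pm\Phi)$ with $t=2h$. Because $q>0$, it follows from (\ref{wall}) that
\[
1-(\kappa+2\delta)^2-Ch^{1/4}\le2\Phi\le1-(\kappa-2\delta)^2+Ch^{1/4}\qquad\text{in }\overline{S_h}.
\]
On $y=h$ we have $\Phi=O(\nu^\infty)$. This proves (\ref{T1}). By (\ref{bern}) and $\delta\le1/10$,
\begin{equation}\label{speed}
\bigl||u|^2-1\bigr|\le8\kappa\delta+Ch^{1/4}\le8\delta(1+2\delta)+Ch^{1/4}\le\tfrac{24}{25}+Ch^{1/4}
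\end{equation}
in $\overline{S_h}$. Hence $u_\theta\ge1/5-Ch^{1/4}$ and $|u|\le7/5+Ch^{1/4}$ there. For $h\le y\le1$ we have $u=u^\kappa+O(h)$, and
\[
u^\kappa\cdot e_\theta\ge\frac{\kappa-\delta(r+r^{-1})}{r}\ge\frac14,
\qquad|u^\kappa|\le\kappa+2\delta\le\frac32 .
\]
So both inequalities in (\ref{O2}) are strict.

To improve (\ref{O3}) we use a barrier. Let $\eta>0$ and an angle $\theta_0$ be given. Choose $b=b(\eta)\ge1$ such that
\[
|\Phi_w(\theta)-\Phi_w(\theta_0)|\le\eta/2+b\bigl(1-\cos(\theta-\theta_0)\bigr).
\]
For an increasing concave function $g$ with $g(0)=0$, put
\[
\Psi:=\pm\bigl(\Phi-\Phi_w(\theta_0)\bigr)-\eta-b\bigl(1-\cos(\theta-\theta_0)\bigr)-g(\psi/\sqrt\nu).
\]
Let $\nu$ be small depending on $\eta$. Then $\Psi\le0$ on $\partial\Omega$, by (\ref{wall}). From (\ref{head}) and (\ref{omphi}) we obtain
\begin{align*}
\LL\Psi&\le\nu\omega^2+Cb+g''|u|^2+\sqrt\nu\,g'|\omega|\\
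&\le K\nu|\nabla\Psi|^2+K\nu^3|\nabla\omega|^2+C_1\bigl((g')^2+b\bigr)+g''/100,
\end{align*}
with absolute constants $K$ and $C_1$. Let $M$ be an absolute bound for $|\Phi|+\max|\Phi_w|$ in $D$, and set
\[
k:=200C_1,\qquad g(s):=k^{-1}\log(1+s/s_0),\qquad s_1:=s_0(e^{kM}-1).
\]
Then $g''=-k(g')^2$ and $g(s_1)=M$. Choose $s_0=s_0(\eta)$ so small that $(g')^2\ge b$ on $[0,s_1]$. With $t=s_1\sqrt\nu$, inequality (\ref{sub}) holds in $D_t$, and $\Psi\le0$ on $\psi=t$. Evaluating (\ref{maxp}) at $\theta=\theta_0$, which was arbitrary, gives
\begin{equation}\label{modulus}
|\Phi-\Phi_w(\theta)|\le\eta+g(\psi/\sqrt\nu)+Ch^{1/4}\qquad\text{in }\overline{D_{s_1\sqrt\nu}} .
\end{equation}
Take $\eta=\varepsilon/4$. In $S_{h^3}$ we have $\psi/\sqrt\nu\le2h^{1/2}$. So (\ref{modulus}) and (\ref{bern}) yield $|u-e_\theta/r|\le\varepsilon/2+Ch^{1/4}$ there, and (\ref{O3}) is strict as well.

\medskip
{\bf 6. Construction of the solution.}

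Let $\mathcal O_\lambda$ be the set of all $f\in X$ which satisfy (\ref{O1})--(\ref{O3}) strictly. The set of pairs $(\lambda,f)$ with $f\in\mathcal O_\lambda$ is bounded and relatively open. By Steps 1--5, its boundary contains no pair with $\lambda$ admissible and $T_\lambda f=f$. Hence $\deg(I-T_\lambda,\mathcal O_\lambda,0)$ is constant along the admissible polygonal path
\[
(\delta,1,1/R)\longrightarrow(\delta,0,1)\longrightarrow(0,0,1).
\]
At its end point, $\mathcal O_\lambda$ is invariant under rotations. It contains $f=0$, because $u[0]=e_\theta/r$. By Lemma \ref{map}, the restriction of $T_\lambda$ to radial functions is linear of rank one, and all its eigenvalues are less than $1$. Theorem \ref{circle} shows that the degree equals $1$.

So for every $R>2$ there is a solution $\omega_R$ of (\ref{approx}) with $\sigma=1$ and $\mu=1/R$ which obeys all the estimates above. In particular $\|m\omega_R\|_*$ is bounded as $R\to\infty$. By elliptic regularity, a subsequence converges to a function $\omega$, locally in $C^1$, and with all derivatives on $\overline{S_{3/4}}$. We have $\|\omega\|_*<\infty$, and the velocities converge to
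\[
u=\nabla^\perp\bigl(\log r-\delta(r-r^{-1})\sin\theta+G\omega\bigr).
\]
The limit satisfies $\curl u=\omega$ and $\LL\omega=0$ in all of $\Omega$, as well as the boundary conditions in (\ref{approx}). Hence $u$ is a smooth solution of (\ref{ns}) with a single-valued pressure. By Lemma \ref{green}, $u\to\delta e_1$ uniformly and $\nabla u\in L^2(\Omega)$. The estimates of Steps 1--5 pass to the limit. Thus (\ref{T1}) holds, and (\ref{T2}) follows from (\ref{pot}) and (\ref{point}).

\medskip
{\bf 7. The force.}

By conservation of momentum and $\Div u=0$,
\[
\FF=\int_{r=3/2}\Bigl(\tfrac12|u|^2e_r-(u\cdot e_r)u-\Phi e_r+\nu\omega e_\theta\Bigr)ds .
\]
On this circle, $\omega$ and the oscillation of $\Phi$ are negligible by (\ref{point}). By (\ref{outer}), so is the difference between $u$ and $\tilde u:=u-\nabla^\perp G(\one_{r>5/4}\,\omega)$. For $r>5/4$ the field $\tilde u$ is irrotational and solenoidal, and
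\[
\tilde u=\delta e_1+\kappa e_\theta/r+O(r^{-2}).
\]
Therefore the integral of $\frac12|\tilde u|^2e_r-(\tilde u\cdot e_r)\tilde u$ over a circle does not depend on the radius. Letting the radius tend to infinity, we find that it equals
\[
-\kappa\delta\int_0^{2\pi}(\sin\theta\,e_r+\cos\theta\,e_\theta)\,d\theta=-2\pi\kappa\delta\,e_2 .
\]
This proves (\ref{T3}). \hfill$\Box$

\medskip
\noindent{\bf Remark:} The threshold $\alpha\ge10$ comes from (\ref{speed}), where we need $8\delta(1+2\delta)<1$. We do not claim that it is optimal. If $\mathrm{Re}$ is fixed and $\alpha\to\infty$, then $\kappa\to1$ by (\ref{T1}). In physical units, with fluid density one, the lift per unit length is then asymptotic to $2\pi\varrho a^2U$.

\begin{cor}\label{lead}
The solution in Theorem \ref{main} satisfies, for every $\eta>0$,
\[
u(x)=\delta e_1+E(x)\bigl(2\pi\kappa\delta\,e_2+\mathfrak r\bigr)+O(|x|^{-1+\eta})\qquad(|x|\to\infty),
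\]
with a constant vector $\mathfrak r$ such that $|\mathfrak r|\le Ce^{-c/\sqrt\nu}$. The constant in the remainder depends on $\eta$ and on the solution.
\end{cor}

\noindent{\bf Proof:} Combine Theorem \ref{smith} with (\ref{T3}). \hfill$\Box$

\medskip
Finally we identify the inviscid limit. The problem (\ref{pr}) below is Prandtl's system in von Mises variables. Its solvability is the condition which selects the circulation in the formal theory \cite{Gl,Wo,DIN}.

\begin{cor}\label{prandtl}
Fix $\delta\in(0,1/10]$, and consider the solutions constructed above along a sequence $\nu\to0$. Then a subsequence has the following properties. The numbers $\kappa$ converge to some $\kappa_0$ with $|\kappa_0-1|\le2\delta$, and $u\to u^{\kappa_0}$ uniformly outside every neighbourhood of $\partial\Omega$. The head $\Phi$, normalized by (\ref{flat}) and regarded as a function of $\theta$ and $Y=\psi/\sqrt\nu$, converges in $L^2_{loc}$ to a bounded function $\Phi_0$. With $q_0:=\kappa_0-2\delta\sin\theta$, this function satisfies $2\Phi_0+q_0^2\ge1/25$ and
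\begin{equation}\label{pr}
\partial_\theta\Phi_0=\sqrt{2\Phi_0+q_0^2}\;\partial_Y^2\Phi_0\ \text{ a.e.},\qquad
\Phi_0|_{Y=0}=\frac{1-q_0^2}{2},\qquad\Phi_0|_{Y=\infty}=0,
\end{equation}
the boundary values being attained in $L^2(0,2\pi)$.
\end{cor}

\noindent{\bf Proof:} The first assertion follows from (\ref{T1}) and (\ref{T2}). For the second, put $W:=\sqrt\nu\,\omega$ and $Y_\nu:=h/(10\sqrt\nu)$. The region $0<Y<Y_\nu$ lies in $S_h$. There (\ref{head}), (\ref{mises}) and (\ref{bern}) give
\[
\partial_YW=\frac{\nu\,\partial_r\omega}{u_\theta},\qquad
\partial_Y\Phi=W+O(\nu^{3/2}|\nabla\omega|),
\]
\[
\partial_\theta\Phi=ru_\theta\,\partial_YW+O(h^{1/4}\nu|\nabla\omega|).
\]
By (\ref{cacc}) and (\ref{expE}), the norm of $\nu\nabla\omega$ in $L^2(\{Y_0<Y<Y_\nu\},d\theta\,dY)$ is bounded for each $Y_0>0$, and it is at most $Ce^{-cY_0}$ for $Y_0\ge1$. On $Y=Y_\nu$, both $W$ and $\Phi$ are $O(\nu^\infty)$. Integrating in $Y$, we see that $W$, $\Phi$, $\partial_Y\Phi$ and $\partial_\theta\Phi$ obey bounds of the same kind, up to $O(\nu^\infty)$.

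Hence a subsequence of $\Phi$ converges weakly in $H^1_{loc}(\{Y>0\})$ and almost everywhere to a function $\Phi_0$ which vanishes at $Y=\infty$. Moreover $W\to\partial_Y\Phi_0$ and $\partial_YW\to\partial_Y^2\Phi_0$ weakly in $L^2_{loc}(\{Y>0\})$. By (\ref{bern}), $ru_\theta\to(2\Phi_0+q_0^2)^{1/2}$ boundedly almost everywhere. This yields the differential equation. The lower bound follows from (\ref{speed}), and the condition at $Y=0$ follows from (\ref{modulus}), since $\eta$ is arbitrary. \hfill$\Box$

\end{document}
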